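\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{Packing arbitrary Hamilton cycles and spanning trees\\ in sparse pseudorandom digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an asymptotically optimal packing theorem for spectral expanders of any degree. For every $\eta>0$ there is a constant $C$ such that every $d$-regular digraph with second singular value at most $d/C$ contains edge disjoint copies of any $(1-\eta)d$ arbitrarily oriented Hamilton cycles. The same holds for oriented spanning trees of bounded degree, and there is an undirected version. The host need not be random, and $d$ may be constant. The case of a single tree is a conjecture of Alon, Krivelevich and Sudakov. The proof rests on a counting theorem, which we obtain by showing that an associated polynomial has no zeros.
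\end{abstract}

\section{Introduction}

A \emph{packing} of digraphs $H_1,\dots,H_t$ into a digraph $G$ is a choice of pairwise edge disjoint copies of them in $G$. A recurring question is whether a well connected host can be filled, or nearly filled, with prescribed spanning subgraphs. For dense hosts much is known. K\"uhn and Osthus \cite{KO} decomposed large regular tournaments into directed Hamilton cycles, and Kim, K\"uhn, Osthus and Tyomkyn \cite{KKOT} showed that dense quasirandom graphs have approximate decompositions into arbitrary graphs of bounded degree.

Among sparse hosts, the best understood are the random graph $\mathcal G(n,p)$ and the random digraph $\mathcal D(n,p)$. Ferber and Long \cite{FL} proved that any $(1-o(1))np$ arbitrarily oriented Hamilton cycles w.h.p.\ pack into $\mathcal D(n,p)$ if $p\gg\log^3n/n$, and they also counted the copies of one such cycle. Their conjecture on the threshold for a single cycle was proved by Montgomery \cite{Mont}. For consistently oriented cycles, Ferber and Mond \cite{FM} found the exact packing number when $p\ge\log^{15}n/n$. Ferber and Samotij \cite{FS} obtained approximate decompositions of $\mathcal G(n,p)$ into spanning trees when $p\ge\log^{36}n/n$. These proofs expose random edges in stages.

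Much less is known for deterministic sparse hosts. An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices whose non-trivial eigenvalues have absolute value at most $\lambda$. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS} proved that such a graph is Hamiltonian once $d/\lambda$ exceeds an absolute constant, and approximate decompositions into Hamilton cycles were found in \cite{DKLMPS}. Alon, Krivelevich and Sudakov \cite{AKS} conjectured that $d/\lambda\ge C(\Delta)$ also forces every spanning tree of maximum degree $\Delta$. The best bound we are aware of, even for a single tree, is $d/\lambda\ge C(\Delta)\log^3n$, due to Hyde, Morrison, M\"uyesser and Pavez-Sign\'e \cite{HMMP}; see \cite{Wang} for a recent discussion.

We show that a constant spectral ratio already gives nearly perfect packings. Call an $n$-vertex digraph with adjacency matrix $A$ \emph{$(d,\delta)$-pseudorandom} if all its in- and out-degrees are $(1\pm\delta)d$ and
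\[
\|A-(d/n)J\|\le\delta d,
\]
where $J$ is the all-ones matrix and $\|\cdot\|$ is the operator norm. An \emph{$(n,\Delta)$-guest} is either an arbitrarily oriented $n$-vertex cycle, or an oriented forest with at most $n$ vertices and maximum degree at most $\Delta$.

\begin{theorem}\label{thm:pack}
For all $\eta>0$ and $\Delta\ge2$ there is $\delta>0$ with the following property. If $G$ is a $(d,\delta)$-pseudorandom digraph on $n$ vertices, then any $(n,\Delta)$-guests $H_1,\dots,H_t$ with $\sum_se(H_s)\le(1-\eta)dn$ pack into $G$.
\end{theorem}

One cannot take $\eta=0$. After $d-1$ directed Hamilton cycles are removed from a $d$-regular digraph, no other orientation of a Hamilton cycle remains.

For $p\ge C\log n/n$, the Chernoff and matrix Bernstein inequalities show that $\mathcal D(n,p)$ is w.h.p.\ $(np,\delta)$-pseudorandom. Theorem \ref{thm:pack} therefore contains the packing theorem of \cite{FL}, at the optimal order of $p$ and for all lists of cycles at once. It also has an undirected form.

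\begin{corollary}\label{cor:und}
For all $\eta>0$ and $\Delta\ge 2$ there is $C$ with the following property. If $G$ is an $(n,d,\lambda)$-graph with $d\ge C\lambda$, then any trees with at most $n$ vertices each, maximum degree at most $\Delta$, and at most $(1-\eta)e(G)$ edges in total pack into $G$.
\end{corollary}

In particular, the conjecture of Alon, Krivelevich and Sudakov holds. Our second theorem counts the copies of one guest.

\begin{theorem}\label{thm:count}
For all $\eta>0$ and $\Delta\ge2$ there is $\delta>0$ such that every $(n,\Delta)$-guest $H$ with $n$ vertices has $(1\pm\eta)^n\,n!\,(d/n)^{e(H)}$ embeddings into every $(d,\delta)$-pseudorandom digraph on $n$ vertices.
\end{theorem}

Both theorems come from a weighted counting theorem with prescribed vertex classes, Theorem \ref{thm:part}. For the packing we remove the guests one at a time, at random. The vertex classes keep the degrees balanced. The error in the count is quadratic in the spectral error of the current host, and this makes the spectral error grow by only a bounded factor during the whole process.

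The counting theorem is proved analytically, without rotations or absorbers, and it gives no efficient algorithm. We write the count in terms of a polynomial and expand this polynomial in the loop series of Chertkov and Chernyak \cite{CC}. Loop series were combined with polymer expansions by Macris and Vuffray \cite{MV}. Other ideas taken from earlier work are credited in Section 2.

\medskip
\noindent\textbf{Notation:} Digraphs have no loops, but may contain both $vw$ and $wv$. The entries of $A-(d/n)J$ show that a $(d,\delta)$-pseudorandom digraph has $n\ge1/\delta$ and $d\ge1/(2\delta)$. We write $(m)_k=m(m-1)\cdots(m-k+1)$, $\langle M,M'\rangle=\sum M(v,w)M'(v,w)$ and $x^U=\prod_{v\in U}x_v$. The diagonal matrix of a vector $x$ is $D_x$. For a set $\Gamma$ of edges of a multigraph, $V(\Gamma)$ is the set of vertices it meets and $\rho(\Gamma)$ is the dimension of its cycle space, ignoring directions. The constant $C$ may change from line to line. It depends on the parameters $\eta,\Delta,K,L,q$ when these are present, but never on $\eps,\theta,D,d,n$.

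\section{Tools}

\subsection{Averaging over circles}

For a function $h(x_1,\dots,x_N)$ holomorphic near $\Omega=\{x:|x_i|\le8\text{ for all }i\}$, let $\Lambda(h)$ be the sum of the coefficients of its square-free monomials, including the constant term. Let $\xi_1,\xi_2,\dots$ be independent copies of $2e^{i\phi}$, where $\phi$ has density $(1+\cos\phi)/2\pi$. Then
\begin{equation}\label{eq:xi}
|\xi_i|=2,\qquad \E\xi_i=1,\qquad \E\xi_i^j=0\ \ (j\ge2),\qquad\text{and so}\qquad\Lambda(h)=\E h(\xi).
\end{equation}
Thus a sum over injective maps is an average of sums over all maps, with bounded vertex weights.

The next lemma uses a complex form of Glauber dynamics. Complex Markov chains were used to exclude zeros by Liu, Wang, Yin and Yu \cite{LWYY}. Here the dynamics is a genuine Markov chain on $\Omega$.

\begin{lemma}\label{lem:zero}
If $p$ is holomorphic near $\Omega$ and $|\partial_ip|\le1/2$ on $\Omega$ for all $i$, then
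\[\min_\Omega|e^p|\le|\Lambda(e^p)|\le\max_\Omega|e^p|.\]
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{eq:xi}. For the lower bound put
\[
\mathcal L(h)=\Lambda(he^p),\qquad b_i=(1+\partial_ip)^{-1}\big|_{x_i=0},\qquad T_ih=(h+b_i\partial_ih)\big|_{x_i=0}.
\]
The operator $(1+\partial_i)|_{x_i=0}$ gives the same result on $he^p$ and on $(T_ih)e^p$. Hence $\mathcal L(T_ih)=\mathcal L(h)$.

Moreover, $T_ih$ is the average of $h$ over $x_i=8e^{i\phi}$ with density $1+\operatorname{Re}(b_ie^{-i\phi})/4$ relative to the uniform measure. This density is at least $1/2$. So $T=T_1\cdots T_N$ is a Markov operator on $\Omega$, and all its transition measures dominate $2^{-N}$ times one fixed probability measure. It follows that $T^jh$ converges uniformly to a constant $\nu(h)$ with $|\nu(h)|\le\max_\Omega|h|$. Therefore $\mathcal L(h)=\nu(h)\mathcal L(1)$. Now take $h=e^{-p}$, for which $\mathcal L(h)=1$.
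\end{proof}

\subsection{An inequality for forests}

We need an extension of the inequality $|\operatorname{per}M|\le\|M\|^r$ for $r\times r$ matrices (see Gurvits \cite{Gur}).

Consider a finite set of \emph{nodes}. Each node has an ordered list of \emph{outputs}, possibly empty, and at most one \emph{input}. Nodes without an input are \emph{roots}. Every input and output has a \emph{type}, and every node has a label which determines the types of its input and outputs. For each type $\omega$ we are given a complex matrix $M_\omega$, with rows indexed by the outputs and columns by the inputs of that type.

A \emph{wiring} is a type-preserving bijection $\pi$ from outputs to inputs which arranges the nodes into a rooted forest. The \emph{form} of a node is then the labelled ordered tree consisting of that node and its descendants.

\begin{lemma}\label{lem:forest}
Prescribe a form for every root. Summing over the wirings that produce these forms,
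\[
\Big|\sum_\pi\prod_oM_{\omega(o)}(o,\pi(o))\Big|\le\prod_o\|M_{\omega(o)}\|,
\]
where $o$ runs over the outputs and $\omega(o)$ is the type of $o$.
\end{lemma}

\begin{proof}
We may assume that $\|M_\omega\|=1$ for all $\omega$. Build a wiring in stages $h=0,1,\dots$, attaching in stage $h$ the non-root nodes whose forms have height $h$. The \emph{state} before stage $h$ consists of:
\begin{itemize}
\item the set of filled outputs;
\item a record of the form attached at each filled output, kept only at nodes which are roots or still have an unfilled output (these forms have height less than $h$);
\item the set of \emph{waiting} inputs, each with the form of its node (these have height $h$).
\end{itemize}
Initially the waiting inputs are those of the non-root nodes without outputs.

A stage has two steps. First the waiting inputs are matched to distinct unfilled outputs. For a fixed filled set and fixed records, the total weight of passing from a set of (input, form) pairs to a set of (output, form) pairs is the permanent of a submatrix of $(\bigoplus_\omega M_\omega)\otimes I$. These permanents form a submatrix of a symmetric tensor power of that matrix, so this step has norm at most $1$.

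Next, each non-root node whose outputs have just become completely filled has its records erased, and its input starts to wait. This step is injective. The erased records can be read from the forms of the waiting inputs, and the outputs filled in this stage are those whose records have height $h$.

Each stage is therefore a contraction on the $\ell^2$-space of states. The wirings in the lemma are exactly the runs which lead from the initial state to one particular final state. So our sum is an entry of a product of contractions.
\end{proof}

\subsection{Counting subgraphs with cycles}\label{sec:cyc}

Consider a loopless multigraph on at most $n$ vertices with non-negative edge weights, and with total weight at most $L$ at each vertex. The weight of a walk or of an edge set is the product of the weights of its edges. Each edge is either \emph{sparse} or \emph{dense}. Let $0<\eps\le1$. Suppose that the weight matrix of the sparse edges is $W=E+F$ with $\|E\|\le L\eps$. Suppose also that $F$ and the weight matrix of the dense edges have entries at most $L/n$ in absolute value.

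In the identity $W^\ell=E^\ell+\sum_{i<\ell}W^iFE^{\ell-1-i}$, all terms but the first have entries at most $C^\ell/n$. So for any vertex set $U$, the sparse walks of length $\ell$ with both ends in $U$ have total weight at most
\begin{equation}\label{eq:walk}
C^\ell|U|\big(\eps^\ell+|U|/n\big).
\end{equation}
The walks of length $\ell$ with both ends in $U$ that use a dense edge have total weight at most $C^\ell|U|^2/n$.

We allow one special vertex $v_0$. An edge set $\Gamma$ is \emph{leafless} if no vertex other than $v_0$ has degree $1$ in $\Gamma$. Let $\Gamma$ be non-empty, connected and leafless, so that $\rho=\rho(\Gamma)\ge1$, and fix a root $v\in V(\Gamma)$. Call $v$, $v_0$ and all vertices of degree at least $3$ \emph{major}. Since $\sum_u(\deg u-2)=2\rho-2$, we have
\begin{equation}\label{eq:major}
\sum_{u\text{ major}}\deg_\Gamma u\le3(2\rho-1)+4\le7\rho .
\end{equation}

\begin{lemma}\label{lem:cyc}
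Let $k\le n$, $\rho\ge1$ and $g>0$, and let $v$ be a vertex. Consider the connected leafless sets $\Gamma$ with $v\in V(\Gamma)$, $|\Gamma|=k$ and $\rho(\Gamma)=\rho$, in which every set $\Gamma'$ of at most $\rho g/2$ sparse edges has $\rho(\Gamma')\le\rho/2$. Their total weight is at most $C^k(\eps^{g/8}+k/n)^{\rho/2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:major}, the major vertices cut $\Gamma$ into at most $4\rho$ paths, possibly closed, which we call ears. An ear is \emph{short} if it is sparse and has length at most $g/8$. The short ears have at most $\rho g/2$ edges in total, so their union has cycle space of dimension at most $\rho/2$. Regard the ears as edges, and extend a maximal forest of short ears to a spanning tree. At least $j=\lceil\rho/2\rceil$ ears outside this tree are not short. Deleting $j$ of them leaves a connected subgraph containing every major vertex.

Depth-first search shows that the connected subgraphs containing $v$ with at most $k$ edges have total weight at most $C^k$. Fix one, with vertex set $U$, and note that $|U|\le2k$. By \eqref{eq:walk}, the possible unordered sets of $j$ deleted ears have total weight at most $C^k(2k)^j(\eps^{g/8}+k/n)^j/j!$. Finally, $(2k)^j/j!\le e^{2k}$.
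\end{proof}

Given $D$ and $n$, put $g(k)=\log(n/k)/(6\log D)$. Call a multigraph \emph{thin} if $\rho(\Gamma)\le|\Gamma|/g(|\Gamma|)$ for all edge sets with $0<|\Gamma|<n$.

\subsection{Sampling edges}

The next lemma follows the method of Bilu and Linial \cite{BL}. Its last part will be used to make a subgraph thin, much as the local lemma is used to obtain large girth in \cite{BFK,Kun}.

\begin{lemma}\label{lem:sample}
Fix $q$, let $d$ be large, and let $d^{1/300}\le d'\le d$. Let $G$ be an $n$-vertex digraph with in- and out-degrees at most $3d$. Give each edge independently a random set of labels from $[q]$, in which each label appears with probability at most $d'/d$. Let $B_c$ be the adjacency matrix of the edges with label $c$, minus its expectation. With probability at least $e^{-n/d}$, the norm of each $B_c$ and the absolute values of its row and column sums are at most $(d')^{0.55}$.

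Suppose also that $\mathcal F$ is a family of edge sets with $\sum_{\Gamma\in\mathcal F:\,v\in V(\Gamma)}(ed'/d)^{|\Gamma|}\le\mu\le1/4$ for every vertex $v$. Then with probability at least $e^{-n/d-2\mu n}$, in addition, no member of $\mathcal F$ has label $1$ on all its edges.
\end{lemma}

\begin{proof}
For a bad event $\mathcal B$, let $s(\mathcal B)$ be the size of a vertex set meeting all edges on which $\mathcal B$ depends, and put $x_{\mathcal B}=\Pr[\mathcal B]e^{s(\mathcal B)}$. Suppose that, for every $v$, the numbers $x_{\mathcal B}$ of the events depending on an edge at $v$ sum to at most $\mu'\le1/2$. The local lemma \cite{AS} then shows that no bad event occurs with probability at least $e^{-2\mu'n}$.

Put $\tau=\sqrt{d'}\log d$. We use three kinds of bad events.
\begin{itemize}
\item A row or column sum of some $B_c$ exceeds $\tau$ in absolute value.
\item $|\one_Y^TB_c\one_{Y'}|>\tau\sqrt{|Y||Y'|}$, where $Y,Y'$ span a connected subgraph of the bipartite graph with biadjacency matrix $A_G$, and $|Y|,|Y'|$ differ by a factor of at most $d'/\log^2d$.
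\item All edges of some $\Gamma\in\mathcal F$ have label $1$.
\end{itemize}
By Bernstein's inequality, the first two kinds have probabilities $\exp(-\Omega(\log^2d))$ and $\exp(-\Omega((|Y|+|Y'|)\log^2d))$. A vertex lies in at most $2(3ed)^s$ connected pairs of total size $s$. So we may take $\mu'=1/(2d)+\mu$.

If no bad event occurs, the rows and columns of $B_c$ have $\ell^1$-norm at most $7d'$. This also handles connected pairs of more unequal sizes. Summing over components with Cauchy--Schwarz gives $|\one_Y^TB_c\one_{Y'}|\le7\tau\sqrt{|Y||Y'|}$ for all $Y,Y'$.

Now apply \cite[Lemma 3.3]{BL} to the symmetrisation of $B_c$. That lemma implies the following: a real matrix whose rows and columns have $\ell^1$-norm at most $R$, and which satisfies $|\one_Y^TB\one_{Y'}|\le\alpha R\sqrt{|Y||Y'|}$ for all $Y,Y'$ with $\alpha\le1/2$, has norm $O(\alpha\log(1/\alpha)R)$. Hence $\|B_c\|=O(\sqrt{d'}\log^2d)$.
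\end{proof}

\subsection{Making degrees equal}

\begin{lemma}\label{lem:reg}
Let $\delta\le1/100$. Suppose that a bipartite graph with parts of size $m$ has degrees $(1\pm\delta)D'$, and that its biadjacency matrix $A$ satisfies $\|A-(D'/m)J\|\le D'/10$. Then it has a $D$-regular spanning subgraph for every integer $0\le D\le(1-20\delta)D'$.
\end{lemma}

\begin{proof}
By the max-flow min-cut theorem, we need $e(Y,\overline{Y'})\ge D(y-y')$ for sets $Y,Y'$ in opposite parts, of sizes $y>y'$. By symmetry we may assume that $y+y'\le m$. If $y-y'\ge y/10$, the degrees give $e(Y,\overline{Y'})\ge D'(y-y')-2\delta D'y$, which suffices. Otherwise the norm bound gives $e(Y,\overline{Y'})\ge(0.99-0.5-0.1)D'y$, which also suffices.
\end{proof}

\begin{lemma}\label{lem:bal}
Let $M$ be a non-negative $m\times m$ matrix whose entries sum to $m$, with $\|M-J/m\|\le\eps\le1/1000$. Suppose that each row or column $v$ has sum $1+r(v)$, where $|r(v)|\le1/100$. Put $\psi(v)=10|r(v)|+100\eps$. Then there is a doubly stochastic matrix $P$ with
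\[
|P(v,w)-M(v,w)|\le(\psi(v)+\psi(w))M(v,w)\quad\text{for all }v,w.
\]
Moreover, $\|\psi\|_2\le C\eps\sqrt m$ and $\|P-J/m\|\le C\eps$.
\end{lemma}

\begin{proof}
On each side $\|r\|_2\le\eps\sqrt m$. We seek a flow between rows and columns with capacities $(\psi(v)+\psi(w))M(v,w)$, with supply $r$ at the rows and $-r$ at the columns. It suffices to show that every set $S$ of at most $m$ rows and columns has boundary capacity at least $\sum_{v\in S}|r(v)|$.

The $M$-weight of the boundary of $S$ is at least $(0.99-1/2-\eps)|S|$. So the term $100\eps$ in $\psi$ provides capacity at least $80\eps|S|$. If $|S|\ge m/4$, this is enough, since $\|r\|_1\le2\eps m$.

Otherwise, by the norm bound, at most $16\eps^2|S|$ members of $S$ send $M$-weight $1/2$ or more into $S$. The capacity $80\eps|S|$ pays for these. Every other $v\in S$ is paid for by the term $10|r(v)|$.

Finally, $\|P-M\|\le\|D_\psi M\|+\|MD_\psi\|\le2(\|\psi\|_2/\sqrt m+\eps)$.
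\end{proof}

\section{Packing}

In this section we prove Theorem \ref{thm:pack}. We first state the counting theorem that it needs, whose proof is in Section 4. We then describe a randomized packing algorithm and analyse it.

\subsection{Embeddings with prescribed classes}

Let $V$ be partitioned into classes $V_1,\dots,V_K$ of size $m$. Let $X\subseteq V$ be a set of at most $K$ dummy vertices; these serve only to deal with divisibility. Put $m_i=|V_i\setminus X|$. Let $H$ be an oriented cycle, or an oriented forest of maximum degree at most $\Delta$, whose vertex set is partitioned into $U_1,\dots,U_K$ with $|U_i|=m_i$.

A \emph{placement} is a bijection $\varphi:V(H)\to V\setminus X$ taking each $U_i$ into $V_i$. Given matrices $Q_{ij}$ indexed by $V_i\times V_j$, let
\[
N(Q)=\E_\varphi\prod_{i,j}\ \prod_{uu'\in E(H)\cap(U_i\times U_j)}mQ_{ij}(\varphi(u),\varphi(u')),
\]
where $\varphi$ is a uniformly random placement.

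\begin{theorem}\label{thm:part}
For all $K,\Delta,L$ there are $C,\eps_*>0$ such that the following hold.
\begin{enumerate}[(i)]
\item Let $0<\eps\le\eps_*$ and let $m$ be large in terms of $\eps$. Suppose that each $Q_{ij}$ is non-negative, vanishes at all pairs $(v,v)$, has row and column sums at most $L$ and total sum $m$, and satisfies $\|Q_{ij}-J/m\|\le\eps$. Then $N(Q)\le\exp(C\eps^2m)$.
\item Let $D$ be large and let $m$ be large in terms of $D$. Let $G$ be a $(d,D^{-80})$-pseudorandom digraph on $V$ with $D^{200}\le d\le2D^{200}$. Suppose that each $P_{ij}$ is doubly stochastic, is entrywise at most $LA_G/d$, and satisfies $\|P_{ij}-J/m\|\le\eps_*$. Then $N(P)\ge\exp(-D^{-1/3}m)$.
\end{enumerate}
\end{theorem}

\subsection{A randomized packing algorithm}

We begin with some reductions. Delete the isolated vertices of the forests, and repeatedly replace two forests with at most $n/2$ vertices each by their disjoint union. Afterwards all guests but one have at least $n/4$ edges. Add isolated vertices so that every guest has $n$ vertices.

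By Lemma \ref{lem:sample} with two complementary labels, a $(d,\delta)$-pseudorandom digraph splits into two $(d/2,\delta+(d/2)^{-0.45})$-pseudorandom digraphs. Split repeatedly, and distribute the guests greedily among the parts, replacing $\eta$ by $\eta/2$. We may therefore assume that
\[
D^{200}\le d\le2D^{200},\qquad\delta\le D^{-85},\qquad t\le5d,
\]
where $D$ is a large constant and $n$ is large in terms of $D$.

Put $B=20/\eta$. We choose the other constants in this order: a large $K$; then $L=20K/\eta$; then a small $T>0$; then a small $\theta_0>0$; and finally $D$. The constants $C$ below do not depend on $T$ or $\theta_0$. Put $\theta_p=B^p\theta_0$.

Let $m=\lceil n/K\rceil$. Add to $G$ a set $X$ of twins of $Km-n$ distinct vertices. For a subdigraph $G'$ of $G$, write $(G')^+$ for the digraph in which these twins have the same neighbours as their originals. Note that $G^+$ is $(d,D^{-80})$-pseudorandom.

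In round $s$ we embed $H_s$ and delete its edges. Let $G_s$ be the remaining digraph and $A_s$ its adjacency matrix, and put
\[
d_s=e(G_s)/n\ge\eta d/2,\qquad\eps_s=\|A_s/d_s-J/n\|.
\]
Round $s$ lies in \emph{phase} $p$ if $pTd<s\le(p+1)Td$. There are at most $5/T+1$ phases, so by the choice of $\theta_0$ all relevant $\theta_p$ are as small as we like. We have $\eps_0\le\theta_0$. We stop and declare failure if $\eps_s>\theta_{p+1}$ after a round $s$ of phase $p$.

Separately, group the rounds into \emph{batches} of $b=\lceil\sqrt d\rceil$ consecutive rounds; the last batch may be shorter. Fix a division of $V(G^+)$ into $K$-tuples.

\medskip\noindent\textbf{Packing algorithm:}
\begin{enumerate}
\item At the start of a batch, let $G_s$ be the current digraph. Distribute each tuple over $V_1,\dots,V_K$ by an independent random bijection. Condition on the event that every vertex of $G_s^+$ has a $1/K$ share of its in-neighbours, and of its out-neighbours, in each class, up to an error of $d^{2/3}$. By Hoeffding's inequality and the local lemma, this event has probability at least $e^{-n/d}$.
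\item Partition each guest of the batch into classes $U_1,\dots,U_K$, as described in Stage 1 below.
\item In round $s$, let $M_{ij}$ be the adjacency matrix of $G_{s-1}^+$ between $V_i$ and $V_j$, scaled to have total sum $m$. Apply Lemma \ref{lem:bal} to obtain $P_{ij}$. Choose a placement $\varphi$ of $H_s$ with probability proportional to its term in $N(P)$, and delete the edges of $\varphi(H_s)$.
\end{enumerate}

\noindent\textbf{Stage 1:} The degrees stay balanced.
\medskip

List the vertices of a guest $H$ so that vertices with the same pair (in-degree, out-degree) are consecutive. For a shift $a\in\mathbb Z_K$, cut the list into consecutive intervals $U_{a+1},\dots,U_{a+K}$ of the required sizes. For every shift, the $\ell$th interval lies between positions $(\ell-1)m-K$ and $\ell m$. The degree pair is constant on all but $2(\Delta+1)^2$ of these $K$ windows.

So for a uniformly random shift, the largest and the smallest out-degree in $U_i$ both have expectation $e(H)/n\pm O(\Delta^3/K)$. The same holds for in-degrees. By Hoeffding's inequality, we can choose shifts for the guests of a batch so that each of these $4K$ quantities, summed over the batch, is within $b^{2/3}$ of its expectation. These shifts define step 2.

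Summing over the batches, we see that however the placements are chosen, all in- and out-degrees of $G_s$ are $d_s\pm O(\Delta^3d/K)$. By the choice of $K$ they are $(1\pm10^{-3})d_s$.

During a batch each vertex loses only $O(\Delta b)$ edges. Hence the row and column sums of $M_{ij}$ are $1\pm1/100$. In phase $p$, with $\theta=\theta_p$, the bound $\eps_{s-1}\le B\theta$ gives
\begin{equation}\label{eq:M}
e_{G_{s-1}^+}(V_i,V_j)=(1\pm C\theta)\,e(G_{s-1})/K^2,\qquad\|M_{ij}-J/m\|\le C\theta .
\end{equation}
Thus Lemma \ref{lem:bal} applies, with $\|\psi\|_2\le C\theta\sqrt m$. The matrices $P_{ij}$ satisfy the hypotheses of Theorem \ref{thm:part}(ii). In particular $N(P)>0$, so step 3 is well defined and gives a copy of $H_s$ in $G_{s-1}$.

\medskip\noindent\textbf{Stage 2:} With positive probability the algorithm never fails.
\medskip

We often use the following bound for non-negative vectors $x,y$, where $A$ is the adjacency matrix of $G$:
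\begin{equation}\label{eq:mix}
x^TAy\le(d/n)\|x\|_1\|y\|_1+\delta d\|x\|_2\|y\|_2 .
\end{equation}

Let $R=\lceil\theta_0^{-2}\rceil$. A \emph{test vector} is a vector $f$ on $V(G)$ with $\|f\|_2^2\le n$ whose entries are multiples of $1/R$ in $[-R,R]$. A vector of squared norm $n$ has at most $n/R^2$ entries outside $[-R,R]$, and by \eqref{eq:mix} these entries have little effect. Deleting them and rounding the others towards zero gives
\begin{equation}\label{eq:net}
\eps_s\le\theta_0+\max_{f,g}\frac1n\big|f^T(A_s/d_s-J/n)g\big|,
\end{equation}
where $f,g$ run over test vectors.

Fix a phase $p$ and test vectors $f,g$, and write $\theta=\theta_p$. Let $h(v,w)=\theta f(v)g(w)$ if this has absolute value at most $1$. Let $h(v,w)=0$ otherwise, and also when $v$ or $w$ is in $X$. Since $\delta R^2$ is tiny,
\begin{equation}\label{eq:test}
\sum_{vw\in E(G)}f(v)^2g(w)^2\le2dn,\qquad\|D_{|f|}AD_{|g|}\|\le2d .
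\end{equation}
In particular,
\begin{equation}\label{eq:clip}
\big|f^TA_sg-\langle h,A_s\rangle/\theta\big|\le2\theta dn .
\end{equation}

Call a batch \emph{bad} for $(p,f,g)$ if at its start, for some $i,j$, the contribution of $V_i\times V_j$ to $\langle h,A_s\rangle$ differs from $\langle h,A_s\rangle/K^2$ by more than $\theta^2dn$. Before the conditioning in step 1, the expected difference is at most $Cn$, and each tuple affects the difference by at most $Cd$. By the bounded differences inequality, a batch is bad with conditional probability at most $e^{-\kappa n}$, given the past. Here $\kappa>0$ depends on $\theta_0$ and $K$ but not on $D$.

Next consider a round $s$ of phase $p$. Let $e_{ij}$ be the number of edges of $H_s$ from $U_i$ to $U_j$. Put
\[
S=\sum_{vw\in\varphi(H_s)}h(v,w),\qquad\bar S=\sum_{i,j}e_{ij}\langle h,P_{ij}\rangle/m .
\]
For either sign, define
\[
\nu_{ij}=\langle e^{\pm h},P_{ij}\rangle/m,\qquad Q_{ij}(v,w)=P_{ij}(v,w)e^{\pm h(v,w)}/\nu_{ij},
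\]
where the exponential is taken entrywise. By \eqref{eq:test} and $P_{ij}\le LA/d$,
\[
\nu_{ij}=1\pm\langle h,P_{ij}\rangle/m+O(\theta^2)=1+O(\theta),\qquad\|Q_{ij}-J/m\|\le C\theta .
\]
The two parts of Theorem \ref{thm:part} now give
\[
\E e^{\pm S}=\frac{N(Q)}{N(P)}\prod_{i,j}\nu_{ij}^{e_{ij}}\le\exp(\pm\bar S+C\theta^2n).
\]
By Markov's inequality, $|S-\bar S|\le C\theta^2n$ except with conditional probability at most $e^{-\kappa n}$. Call the round \emph{bad} for $(p,f,g)$ if this bound fails.

For one triple $(p,f,g)$, the probability of more than $d^{1/4}$ bad batches, or more than $d^{1/4}$ bad rounds, is at most $2(5de^{-\kappa n})^{d^{1/4}}$. There are at most $(5/T+1)(2R^2+1)^{2n}$ triples. As $D$ is large, with positive probability this happens for none of them. Fix such an outcome.

Suppose that round $s$ of phase $p$ is not bad and does not lie in a bad batch. By Lemma \ref{lem:bal} and \eqref{eq:mix}, replacing $P_{ij}$ by $M_{ij}$ changes $\langle h,P_{ij}\rangle$ by at most
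\[
\frac{C\theta}d\sum_{vw\in E(G)\cap(V_i\times V_j)}|f(v)g(w)|(\psi(v)+\psi(w))\le C\theta^2n .
\]
Use \eqref{eq:M}, the bound $|\langle h,A_{s-1}\rangle|\le C\theta dn$, and the fact that at most $bn$ edges have been deleted since the batch began. We obtain
\[
S=e(H_s)\frac{\langle h,A_{s-1}\rangle}{e(G_{s-1})}\pm C\theta^2n .
\]
Equivalently, $Y_s=\langle h,A_s\rangle/d_s$ satisfies $|Y_s-Y_{s-1}|\le C\theta^2n/d$. There are $O(d^{3/4})$ other rounds, and each of them changes $Y_s$ by at most $Cn/d$. So during phase $p$, up to and including any first failure, $Y_s$ changes by at most
\[
CT\theta^2n+Cd^{-1/4}n\le\theta^2n,
\]
by the choice of $T$ and $D$.

At the start of the phase the spectral error is at most $\theta$. Apply \eqref{eq:clip} at that time and at time $s$, and then apply \eqref{eq:net}. This gives
\[
\eps_s\le\theta+8\theta/\eta+\theta+\theta_0\le B\theta=\theta_{p+1}.
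\]
So there is no first failure, and Theorem \ref{thm:pack} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor:und}]
Orient $G$ arbitrarily, so that $A_G=A'+A'^T$. By Lemma \ref{lem:sample}, we can write $A'=A_1+A_2$, where each part differs from $A'/2$ by at most $d^{0.55}$ in norm and in every row and column sum. Then $A_1+A_2^T$ is a $(d/2,\lambda/d+4d^{-0.45})$-pseudorandom orientation of $G$. Here $d\ge C/2$. Orient the trees arbitrarily and apply Theorem \ref{thm:pack}.
\end{proof}

\section{Counting}

In this section we prove Theorems \ref{thm:part} and \ref{thm:count}. Throughout, $n=Km$.

\subsection{Sums over forests}

Properly number the edges of $H$ using $\Delta+1$ numbers. The \emph{colour} of an edge is the triple consisting of the class of its tail, the class of its head, and its number. There are $q=K^2(\Delta+1)$ colours. The \emph{port} of an edge at one of its ends is its colour, together with the information whether this end is the tail or the head.

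A \emph{shape} is a coloured oriented tree with between $2$ and $n$ vertices, in which the ports at each vertex are distinct and agree on the class of that vertex. Shapes are taken up to isomorphism. They have no non-trivial automorphisms, and at most $C^s$ of them have $s$ vertices. A copy of a shape in $H$ is determined by the image of one vertex. An \emph{activity} is a complex function $f$ on shapes with $|f(S)|\le64^{|V(S)|}$.

We allow a separate matrix $Q_c$ for each colour in the definition of $N$. Let $E_c$ be obtained from $Q_c-J/m$ by setting to zero the entries $(v,v)$ and the rows and columns in $X$. We extend $E_c$ by zeros to $V\times V$. Define
\[
Z(f)=\sum_\Phi\ \prod_{S}f(S)\prod_{vw\in\Phi}E_{c(vw)}(v,w).
\]
Here $\Phi$ runs over the coloured oriented forests on $V\setminus X$ whose non-trivial components $S$ are shapes.

For $F\subseteq E(H)$, let $v_i(F)$ be the number of vertices of $U_i$ that $F$ meets. Let $I(F)$ be the sum of $\prod_{e\in F}E_{c(e)}(\varphi(e))$ over the class-preserving injections $\varphi$ of $V(F)$ into $V\setminus X$. Writing $mQ_c=1+mE_c$ on every edge gives
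\begin{equation}\label{eq:N}
N=\sum_{F\subseteq E(H)}\frac{m^{|F|}I(F)}{\prod_i(m_i)_{v_i(F)}} .
\end{equation}
Note that $m^v/(m_i)_v\le3^v$ for large $m$. Suppose that $\|E_c\|\le\eps$ for all $c$. If $H$ is a cycle, then by \eqref{eq:xi} the term $F=E(H)$ is at most $3^nn(2\eps)^{n-K}$ in absolute value. This is negligible in everything below, and we omit it.

All other sets $F$ are forests. Writing $c(F)$ for the number of components, put
\[
W(t_1,\dots,t_K)=\sum_{F\text{ a forest}}m^{-c(F)}I(F)\prod_it_i^{v_i(F)} .
\]
Then $N$ is obtained from $W$ by replacing each $t_i^v$ with $m^v/(m_i)_v$.

Take a variable $y_u$ for each $u\in V(H)$, write $i(u)$ for the class of $u$, and define
\[
f_{t,y}(S)=\frac1m\sum_{\substack{S'\subseteq H\\S'\cong S}}\ \prod_{u\in V(S')}t_{i(u)}y_u .
\]
The square-free monomials in $y$ correspond to vertex disjoint copies in $H$. Therefore
\begin{equation}\label{eq:W}
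W(t)=\Lambda\big(y\mapsto Z(f_{t,y})\big).
\end{equation}
If all $|t_i|\le4$ and all $|y_u|\le8$, then $f_{t,y}$ is an activity. It remains an activity if one variable $y_u$ is allowed to have modulus up to $m/4$, because $u$ lies in at most $|V(S)|$ copies of $S$.

\begin{lemma}\label{lem:upper}
Let $\eps$ be sufficiently small. Suppose that each $E_c$ has zero diagonal and rows and columns of $\ell^1$-norm at most $L$, and that $\|E_c\|\le\eps$ and $|\one^TE_c\one|\le\eps^2n$. Then $|Z(f)|\le\exp(C\eps^2n)$ for every activity $f$.
\end{lemma}

\begin{proof}
Give vertex $v$ a weight $x_v$. Then
\[
Z(f)=\Lambda(e^{p_1+p_2}Z')=\E\big[e^{p_1(\xi)+p_2(\xi)}Z'(\xi)\big].
\]
Here $p_1$ is the sum over single edges, and $p_2$ is the sum over longer paths. The sum $Z'$ is over forests in which every component has a \emph{branch vertex}, meaning a vertex of degree at least $3$. Only square-free monomials matter. So in these sums we require the branch vertices to have distinct images, and impose no other injectivity.

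A path with $\ell$ edges is described by its \emph{word} $\omega$ of colours and directions. Summing over its inner vertices gives a matrix $M_\omega$, which is a product of matrices $E_c$, $E_c^T$ and $D_\xi$. It has norm at most $(2\eps)^\ell$ and rows of $\ell^1$-norm at most $C^\ell$. In particular, $|p_2(\xi)|\le n\sum_{\ell\ge2}(C\eps)^\ell\le C\eps^2n$.

Next, $p_1(x)=x^TMx$, where $M$ has zero diagonal, $\|M\|\le C\eps$ and $|\one^TM\one|\le C\eps^2n$. Write $\xi=\one+\zeta$, and let $Y$ be a uniformly random vertex set. Then
\[
p_1(\xi)-\one^TM\one=\E_Y\sum_{v\in Y}\zeta_vu_v,\qquad u=2(M+M^T)\one+4MD_{\one_{\overline Y}}\zeta .
\]
The vector $u$ is independent of $(\zeta_v)_{v\in Y}$ and has $\|u\|_2\le C\eps\sqrt n$. Jensen's inequality and Hoeffding's lemma give $\E|e^{p_1(\xi)}|\le\exp(C\eps^2n)$.

It remains to bound $Z'(\xi)$. Root each component at one of its branch vertices, with weight one over their number. Fix the set of images of the branch vertices, of size $b$ say. For each of them fix a label $\sigma$. The label lists the words of the bare paths leaving that vertex, and marks each path as pendant, as an output, or as the input. Let $\ell(\sigma)$ be the total length of these paths. There are at most $C^\ell$ labels with $\ell(\sigma)=\ell$.

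If the forest has $k$ edges, there are at most $C^k$ possible lists of root forms. Each list determines the product of the activities and root weights, and this product is at most $C^k$. By Lemma \ref{lem:forest}, the sum over wirings is at most $C^k\eps^{k'}$, where $k'$ is the total length of the non-pendant paths.

The pendant paths at a vertex $v$ with label $\sigma$ give the factor $\prod_\omega(M_\omega\xi)(v)$. Apply Cauchy--Schwarz to the two longest, and the $\ell^1$ bound to the others. The absolute values of this factor then sum over $v$ to at most $nC^{\ell(\sigma)}\eps^{\ell_1+\ell_2}$. Here $\ell_1,\ell_2$ are the two greatest pendant lengths, taken to be $0$ when absent.

We now count the powers of $\eps$. Consider a component with $b'$ branch vertices, and let $j_v$ be the number of pendant paths at $v$. It has $b'-1$ non-pendant paths. Also $\sum_v\min(j_v,2)\ge b'+1$, since for $b'\ge2$ a branch vertex with $i$ non-pendant paths has $\min(j_v,2)\ge3-i$. Taking one power of $\eps$ from each path counted here gives $\eps^{2b}$ overall.

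Share the remaining powers on each non-pendant path between its two ends. By considering its longest path, we see that a vertex with label $\sigma$ receives at least $(\ell(\sigma)/2q-1)_+/2$ further powers. The sum over labels therefore converges, and
\[
|Z'(\xi)|\le\sum_b(C\eps^2n)^b/b!=\exp(C\eps^2n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:part}(i)]
Here $\|E_c\|\le2\eps$ and $|\one^TE_c\one|\le C$. By Lemma \ref{lem:upper}, \eqref{eq:xi} and \eqref{eq:W}, we have $|W(t)|\le\exp(C\eps^2n)$ when all $|t_i|\le4$. So a coefficient of $W$ of total degree $v$ is at most $4^{-v}\exp(C\eps^2n)$. Since $m^v/(m_i)_v\le3^v$, the result follows from \eqref{eq:N}.
\end{proof}

\subsection{The forest sum does not vanish}

For a digraph $G$ on $V$, let $G/X$ be the multigraph obtained by deleting the edges inside $X$ and identifying $X$ to a single vertex $v_0$. If $X$ is empty, there is no $v_0$.

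\begin{proposition}\label{prop:core}
Let $\eps$ be small in terms of $K,\Delta,L$, let $D$ be large in terms of $\eps$, and let $n$ be large in terms of $D$. Let $G^*$ be a digraph on $V$ with degrees at most $LD$ and $\|A_{G^*}-(d'/n)J\|\le D^{2/3}$ for some $d'\le LD$, such that $G^*/X$ is thin.

Suppose that $G^*$ has edge disjoint subdigraphs $G_c$, one for each colour, where $G_c$ is $D$-regular from the tail class of $c$ to its head class. Suppose also that $Q_c=A_{G_c}/D$ satisfies $\|Q_c-J/m\|\le\eps$. Then, for every activity $f$,
\[
e^{-Cn/D}\le|Z(f)|\le e^{Cn/D}.
\]
\end{proposition}

For each colour $c$, introduce a \emph{sparse link} of weight $w_a=1/D$ for every edge $a$ of $G_c$. Also introduce a \emph{dense link} of weight $w_a=-1/m$ from each vertex in the tail class of $c$ to each other vertex in its head class. Delete the links inside $X$ and identify $X$ to $v_0$.

For $v,w\notin X$, the entry $E_c(v,w)$ is the total weight of the links of colour $c$ from $v$ to $w$. Each vertex outside $X$ has, for each port of its class, exactly $D$ sparse links and $m(c)$ dense links, where $m(c)\in\{m-1,m\}$.

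Let $Z_z$ be the forest sum with all link weights multiplied by $z$, where $|z|<5$. We want to estimate $Z_1=Z(f)$. The proof has three stages.

\medskip\noindent\textbf{Stage 1:} Expanding $Z_z$ over leafless sets of links.
\medskip

Let $\mathcal H$ be the disjoint union of all shapes. Choose numbers $b_u$ for its vertices with $\prod_{u\in V(S)}b_u=f(S)$ for each shape $S$. For each class $i$ put
\[
\Psi_i(s)=1+\sum_{u\in V(\mathcal H)\text{ of class }i}b_u\prod_{e\ni u}s_{u,e}.
\]
For every link $a$, every end $v$ of $a$, and every edge $e$ of $\mathcal H$ with the colour of $a$, take a variable $t_{a,v,e}$. For $v\in V_i\setminus X$, let $\Psi_v$ be $\Psi_i$ evaluated at $s_{u,e}=\sum_at_{a,v,e}$. This sum is over the links whose port at $v$ equals the port of $e$ at $u$. Put $\Psi_{v_0}=1$. Each $\Psi_v$ is affine in the variables of any one link.

Let $a$ be a link from $v$ to $w$. For affine functions $g,h$ of its variables at $v$ and at $w$ respectively, define
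\[
\mathcal L_a(gh)=g(0)h(0)+zw_a\nabla g\cdot\nabla h .
\]
Then
\begin{equation}\label{eq:hol}
Z_z=\Big(\prod_a\mathcal L_a\Big)\prod_v\Psi_v .
\end{equation}
Indeed, a term on the right is a set of links together with a covering map onto some components of $\mathcal H$, and a connected cover of a tree is a copy of that tree.

We now choose the point about which to expand. Put
\[
\Theta(\mu,\sigma)=\sum_Sf(S)\prod_{u\in V(S)}\mu_{i(u)}\prod_{e\in E(S)}\sigma_{c(e)} .
\]
Let $\chi(x)=1+x+\cdots$ be the solution of $\chi=1+x\chi^2$ near $x=0$. Consider the equations
\begin{equation}\label{eq:fix}
\mu_i=1-\mu_i\,\partial_{\mu_i}\Theta,\qquad
\sigma_c=z\chi\Big(\frac{z\beta_c}D\Big)-\frac{z\,m(c)}m\chi\Big(-\frac{z\beta_c}m\Big),\qquad\text{where }\beta_c=\partial_{\sigma_c}\Theta .
\end{equation}
On the polydisc given by $|\mu_i-1|\le D^{-1/3}$ and $|\sigma_c|\le D^{-2/3}$ we have $|\beta_c|\le C$. The right-hand sides of \eqref{eq:fix} map this polydisc into a copy of itself shrunk by a factor $CD^{-1/3}$. By Cauchy's estimates they define a contraction on the polydisc of half the radii. So \eqref{eq:fix} has a solution which is holomorphic in $z$, and it satisfies $|\mu_i-1|,|\sigma_c|\le C/D$.

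For an edge $e=uu'$ of $\mathcal H$, consider the component of $u$ after $e$ is deleted. Let $\alpha_{u,e}$ be the product of the numbers $\mu_{i(x)}b_x$ over its vertices $x$ and the numbers $\sigma_{c(e')}$ over its edges $e'$. Define $\alpha_{u',e}$ in the same way. At the point $s_{u,e}=\sigma_{c(e)}\alpha_{u',e}$, equations \eqref{eq:fix} give
\begin{equation}\label{eq:BP}
\mu_i\Psi_i=1,\qquad\mu_i\frac{\partial\Psi_i}{\partial s_{u,e}}=\alpha_{u,e},\qquad\sum_{e=uu'\text{ of colour }c}\alpha_{u,e}\alpha_{u',e}=\beta_c .
\end{equation}

For a link $a$ of colour $c$ from $v$ to $w$, put $\chi_a=\chi(zw_a\beta_c)$. Let $\alpha$ and $\alpha'$ be the vectors of the numbers $\alpha_{u,e}$ at the tails and at the heads of the edges $e$ of colour $c$. Evaluate at
\[
t_{a,v}=zw_a\chi_a\alpha',\qquad t_{a,w}=zw_a\chi_a\alpha .
\]
By the second equation in \eqref{eq:fix}, each $\Psi_v$ with $v\ne v_0$ is then evaluated at the point in \eqref{eq:BP}.

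Put $\widetilde\nabla g=\nabla g-\alpha g$ and $\widetilde\nabla h=\nabla h-\alpha'h$. From $\chi_a=1+zw_a\beta_c\chi_a^2$ we get $g(0)=g/\chi_a-zw_a\chi_a\,\alpha'\cdot\widetilde\nabla g$, and similarly for $h$. Substituting,
\begin{equation}\label{eq:link}
\chi_a\mathcal L_a(gh)=gh+zw_a\chi_a\,\widetilde\nabla g\cdot\widetilde\nabla h+(zw_a)^2\chi_a^3\,(\alpha'\cdot\widetilde\nabla g)(\alpha\cdot\widetilde\nabla h).
\end{equation}
Insert this into \eqref{eq:hol}, and let $\Gamma$ be the set of links at which the term $gh$ is not chosen. By \eqref{eq:BP} we have $\widetilde\nabla\Psi_v=0$ for $v\ne v_0$, so only leafless sets contribute. We obtain
\begin{equation}\label{eq:loop}
Z_z=\mathcal B(z)R(z),\qquad\mathcal B(z)=\prod_{v\ne v_0}\mu_{i(v)}^{-1}\prod_a\chi_a^{-1},\qquad R(z)=\sum_{\Gamma\text{ leafless}}W_\Gamma(z),
\end{equation}
with $W_\emptyset=1$. The links of each colour have total weight $O(1)$, and $\sum_aw_a^2\le Cn/D$. Therefore $|\log\mathcal B(z)|\le Cn/D$.

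To describe $W_\Gamma$, \emph{decorate} each link of $\Gamma$ in one of eight ways. The link is of the \emph{first} or \emph{second kind}, according to which of the last two terms of \eqref{eq:link} is used. Each of its ends is \emph{active} or \emph{passive}, according to whether the derivative or the other part of $\widetilde\nabla$ is used. Ends at $v_0$ must be passive.

Form a graph $\Gamma^*$ as follows. Replace each link of the second kind by two links, each keeping one of the old ends and having a new passive end. Then detach every passive end to form a new leaf. Call the non-trivial components of $\Gamma^*$ \emph{pieces}.

By \eqref{eq:BP}, the sum over the labels $e$ factorises over the pieces. A piece $T$ contributes $F(T)=0$ unless it is a shape. If it is a shape, it contributes
\[
F(T)=\sum_{S}\ \sum_{\text{embeddings }T\to S}f(S)\prod_{u\in V(S)}\mu_{i(u)}\prod_{e\in E(S)\setminus E(T)}\sigma_{c(e)} .
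\]
Since $|\sigma_c|\le C/D$, we have $|F(T)|\le C^{e(T)}$. In summary,
\begin{equation}\label{eq:WG}
W_\Gamma=\sum_{\text{decorations}}\pm\prod_{a\text{ of the first kind}}zw_a\chi_a\prod_{a\text{ of the second kind}}(zw_a)^2\chi_a^3\prod_{\text{pieces }T}F(T),
\end{equation}
where the sign depends only on the decoration. So $W_\Gamma$ is multiplicative over components, has a zero of order at least $|\Gamma|$ at $z=0$, and satisfies $|W_\Gamma|\le C^{|\Gamma|}\prod_{a\in\Gamma}|w_a|$.

\medskip\noindent\textbf{Stage 2:} Two bounds on the terms of the expansion.
\medskip

Let $|z|\le4$ and let all $|x_v|\le8$. We consider two kinds of sums.
\begin{itemize}
\item $S_{k,\rho,v}(x)$ is the sum of $W_\Gamma x^{V(\Gamma)\setminus\{v\}}$ over the connected leafless $\Gamma$ with $v\in V(\Gamma)$, $|\Gamma|=k$ and $\rho(\Gamma)=\rho$.
\item $S'_{k,r}(x)$ is the sum of $W_\Gamma x^{V(\Gamma)}$ over the leafless $\Gamma$ with $|\Gamma|=k$ and $|V(\Gamma)|=k-r$, in which every component contains $v_0$ or a vertex of degree at least $3$.
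\end{itemize}
Put $\gamma=1/288$. We claim that
\begin{align}
|S_{k,\rho,v}|&\le C^k(k/n)^{\gamma\rho},&|S'_{k,r}|&\le C^k(k/n)^{\gamma r}\exp(n^{1-\gamma})&&\text{for }k<n,\label{eq:a}\\
|S_{k,\rho,v}|&\le(C\eps)^kn^{21\rho},&|S'_{k,r}|&\le(C\eps)^kn^{10}(n/k)^{12r},\label{eq:b}
\end{align}
where the last bound is claimed only for $k\le\eps n$.

For \eqref{eq:a} we take absolute values. Apply Lemma \ref{lem:cyc} to the multigraph consisting of the dense links and all edges of $G^*/X$, the latter with weight $1/D$. Use $g=g(k)$, and $D^{-1/3}$ in place of $\eps$. Thinness gives the hypothesis on sparse subsets, and $(D^{-1/3})^{g/8}=(k/n)^{1/144}$. This proves the first bound.

It follows that the connected sets with parameters $k_i\le k$ and $\rho_i$ have total absolute weight at most $n^{1-\gamma}C^{k_i}(k/n)^{\gamma(\rho_i-1)}$. We have $r=\sum(\rho_i-1)$ over the components. Summing over unordered families of components gives the second bound.

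For \eqref{eq:b} we use cancellation along paths. Define major vertices as in Section \ref{sec:cyc}, with no root in the case of $S'$. The \emph{core} of $\Gamma$ is the set of its links that meet a major vertex. Let $j$ be its size. For $S$ we have $j\le7\rho$ by \eqref{eq:major}, and for $S'$ the same count gives $j\le6r+5$.

The other links form vertex disjoint paths, which we call \emph{threads}. They pair up the \emph{terminals}, which are the non-major vertices of degree $1$ in the core. Their inner vertices avoid the core and $v_0$. Conversely, any such system of paths extends the core to a leafless set with that core.

The decorated cores of size $j$ have total absolute weight at most $(Cn)^j/j!$. Fix one. For each terminal, fix also the word $\omega$ of colours, directions and decorations of its thread, read from that terminal. There are at most $C^k$ choices. Only terminals with mutually reversed words can be paired. Once the pairing is given, the pieces are determined up to isomorphism.

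Now sum over the inner vertices and links of the threads, using \eqref{eq:xi} to keep the inner vertices distinct. For fixed $\xi$, a thread with word $\omega$ between terminals $v$ and $w$ contributes $M_\omega(v,w)$. The matrix $M_\omega$ is a product of diagonal matrices of norm at most $16$ and of one matrix for each link. Up to transposition, and to deleting rows and columns, the matrix for a link of the first kind is
\[
z\chi(z\beta_c/D)\,Q_c-z\chi(-z\beta_c/m)\,J/m .
\]
This has norm at most $C\eps$, also after its diagonal is removed. The matrix for a link of the second kind has norm at most $C/D$. Hence $\|M_\omega\|\le(C\eps)^{\ell}$ for a word of length $\ell$.

In the case of $S$, we simply fix the pairing, in at most $n^j$ ways. The total is at most $\sum_{j\le7\rho}C^kn^{2j}\eps^{k-j}$, and $1/\eps\le n$. This gives the first bound in \eqref{eq:b}.

In the case of $S'$ there is no restriction on the pairing, and we sum over all pairings with Lemma \ref{lem:forest}. Call a thread \emph{intact} if all its links are of the first kind with two active ends, and \emph{broken} otherwise. Delete from $\Gamma^*$ the links and inner vertices of the intact threads, and call the remaining components \emph{blocks}. A broken thread does not join its terminals in $\Gamma^*$, so the blocks do not depend on the pairing.

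The blocks that meet no intact thread contribute a fixed factor of size at most $C^k$. The other blocks are joined by the intact threads into pieces, and the weight is zero if this creates a cycle. In each of these pieces choose a root block, with weight one over the number of its blocks, and direct the intact threads away from the root. Direct each broken thread in both ways, with weight $1/2$ each. Fix, in at most $2^j$ ways, which terminals are tails and which are heads.

The sum over pairings is now a product of two sums.
\begin{itemize}
\item The broken threads give a product of permanents, which is a special case of Lemma \ref{lem:forest}.
\item The intact threads give a sum over wirings. The nodes are the blocks, and the types are the words. A block is labelled by its isomorphism class, with the terminals of its intact threads and their words marked. The forms of the roots determine the factors $F(T)$ and the root weights. A list of forms is described by a plane forest with $O(k)$ edges and boundedly many marks on each, so there are at most $C^k$ lists.
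\end{itemize}
By Lemma \ref{lem:forest}, the sum over pairings is at most $C^k\eps^{k-j}$. Using $k^j/j!\le e^k$, we get
\[
|S'_{k,r}|\le(C\eps)^k\big(n/(\eps k)\big)^{6r+5}.
\]
For $k\le\eps n$ we have $1/\eps\le n/k$, and the second bound in \eqref{eq:b} follows.

\medskip\noindent\textbf{Stage 3:} Showing that $R(1)\ne0$.
\medskip

Put $k_0=n^{1-\gamma/8}$ and $\Xi=n^{1-\gamma/5}$. For $\kappa\in\{1/2,\gamma/8\}$ and $k\le n^{1-\kappa}$, take the weighted geometric mean of \eqref{eq:a} and \eqref{eq:b}, giving weight $\kappa\gamma/50$ to \eqref{eq:b}. Since $\eps$ is small, this yields
\[
|S_{k,\rho,v}|\le4^{-k}n^{-\kappa\gamma/2}.
\]
Let $p(x)$ be the sum of $W_\Gamma x^{V(\Gamma)}$ over the non-empty connected leafless $\Gamma$ with $|\Gamma|\le k_0$. Use $\kappa=1/2$ for $k\le\sqrt n$, and $\kappa=\gamma/8$ for larger $k$. We get $|\partial_vp|\le n^{-\gamma/4}$ for all $v$, and so $|p|\le\Xi$.

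Now $R_0=\Lambda(e^p)$ is the part of $R$ in which all components have at most $k_0$ links. By Lemma \ref{lem:zero},
\begin{equation}\label{eq:R0}
e^{-\Xi}\le|R_0(z)|\le e^{\Xi}\qquad(|z|\le4).
\end{equation}

Next we bound $R$ from above. Let $p_0(x)$ be the sum of $W_\Gamma x^{V(\Gamma)}$ over all cycles $\Gamma$ avoiding $v_0$. This is $\sum_{k}\sum_{v\ne v_0}x_vS_{k,1,v}/k$ evaluated with $x_{v_0}=0$. The estimate above for $k\le\sqrt n$, together with \eqref{eq:b} for larger $k$, gives $|p_0|\le\Xi$.

Let $S'=1+\sum_{1\le k\le\eps n}\sum_rS'_{k,r}$. The geometric mean of \eqref{eq:a} and \eqref{eq:b}, with weight $\gamma/20$ on \eqref{eq:b}, gives $|S'|\le e^\Xi$. So $R_1=\Lambda(S'e^{p_0})$ satisfies $|R_1|\le e^{2\Xi}$ for $|z|\le4$.

The sum $R_1$ includes every $W_\Gamma$ with $|\Gamma|\le\eps n$, so $R-R_1$ has a zero of order at least $\eps n$ at $z=0$. By Lemma \ref{lem:upper} and \eqref{eq:loop}, we have $|R|\le\exp(C\eps^2n)$ for $|z|\le4$. Schwarz's lemma now gives
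\[
|R-R_1|\le2^{-\eps n}\exp(C\eps^2n)\le1\qquad(|z|\le2).
\]
In particular, $|R-R_0|\le3e^{2\Xi}$ for $|z|\le2$.

The function $R-R_0$ has a zero of order at least $k_0$ at $z=0$, and $k_0$ is much larger than $\Xi$. A second application of Schwarz's lemma gives
\[
|R(1)-R_0(1)|\le3e^{2\Xi}2^{-k_0}\le e^{-\Xi}/2 .
\]
Together with \eqref{eq:loop} and \eqref{eq:R0}, and since $\Xi\le n/D$, this proves Proposition \ref{prop:core}. \qed

\subsection{From forests to embeddings}

\begin{lemma}\label{lem:N}
Under the hypotheses of Proposition \ref{prop:core}, we have $N(Q)\ge e^{-Cn/D}$.
\end{lemma}

\begin{proof}
Fix $t$ with all $|t_i|\le4$. By Proposition \ref{prop:core}, the function $y\mapsto Z(f_{t,y})$ has a holomorphic logarithm $p$ near $\Omega$, with $|\operatorname{Re}p|\le Cn/D$.

In each single variable $y_u$, the function $p$ extends to the disc of radius $m/4$ with the same bound on its real part. Hence $|\partial_up|\le Cn/(Dm)\le1/2$ on $\Omega$. Lemma \ref{lem:zero} and \eqref{eq:W} give
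\[
e^{-Cn/D}\le|W(t)|\le e^{Cn/D}.
\]
Since $W$ is real and $W(0)=1$, it follows that $W\ge e^{-Cn/D}$ on $[0,4]^K$.

Let $\tau_1,\dots,\tau_K$ be independent, where $m/\tau_i$ has the Gamma distribution with density $s^{m_i}e^{-s}/m_i!$. Then $\E\tau_i^v=m^v/(m_i)_v$ for $v\le m_i$. So $N=\E W(\tau)$, up to the negligible term omitted above.

Cauchy's estimates for the coefficients give
\[
|W(\tau)|\le(m+1)^Ke^{Cn/D}\prod_i\max(1,\tau_i/4)^{m_i}.
\]
Also,
\[
\E\big[(\tau_i/4)^{m_i}\one_{\tau_i>4}\big]\le(m/4)^{m_i}/m_i!\le(3/4)^{m_i}.
\]
Thus $\tau\in[0,4]^K$ with probability at least $1/2$, and the complementary event contributes at most $(4/5)^m$ in absolute value. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:part}(ii)]
Put $D'=D+D^{3/5}$ and $d'=2qLD$. Independently, put each edge of $G$ into $G^*$ with probability $d'/d$. Give an edge $vw\in V_i\times V_j$ each colour $c$ with these classes with probability $D'P_{ij}(v,w)$. Arrange that the colours are mutually exclusive and that all coloured edges lie in $G^*$.

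We apply Lemma \ref{lem:sample}, with membership of $G^*$ as label $1$. Let $\mathcal F$ consist of the minimal edge sets $\Gamma$ of $G/X$ with $k=|\Gamma|<n$ and $\rho=\rho(\Gamma)>k/g$, where $g=g(k)$. Since $g(\cdot)$ is decreasing, each such set is connected and has minimum degree at least $2$. Give the edges of $G/X$ weight $1/d$, and note that $k/n=D^{-6g}$. There are two cases.
\begin{itemize}
\item If $\rho=1$, then $\Gamma$ is a cycle and $k<g$. By \eqref{eq:walk}, such cycles through a given vertex have total weight at most $C^k(D^{-80k}+1/n)\le C^kD^{-6k}$.
\item If $\rho\ge2$, then minimality gives $k-1\ge(\rho-1)g\ge\rho g/2$. So every subset with at most $\rho g/2$ edges is proper, and by minimality its cycle space has dimension at most $\rho/2$. By Lemma \ref{lem:cyc}, such sets through a given vertex have total weight at most $C^kD^{-3g\rho}\le C^kD^{-3k}$.
\end{itemize}
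We may therefore take $\mu=1/D\ge\sum_kk\,(Ced'D^{-3})^k$ in Lemma \ref{lem:sample}.

With probability at least $e^{-3n/D}$, then, $G^*$ satisfies the hypotheses of Proposition \ref{prop:core} with a larger $L$, and each colour class has degrees $(1\pm CD^{-0.45})D'$. By Lemma \ref{lem:reg}, each colour class contains a $D$-regular subdigraph $G_c$. The deleted edges have maximum degree at most $2D^{3/5}$, so $\|A_{G_c}/D-J/m\|\le2\eps_*$.

By Lemma \ref{lem:N}, at least a proportion $(D/m)^{e(H)}e^{-Cn/D}$ of all placements then send every edge of $H$ to an edge of the same colour. The expected proportion is exactly $(D'/m)^{e(H)}N(P)$. Hence
\[
N(P)\ge(D/D')^ne^{-Cn/D}\ge\exp(-D^{-1/3}m).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Take $K=1$, $X=\emptyset$ and $Q=nA_G/e(G)$. The number of embeddings is $n!\,(e(G)/n^2)^{e(H)}N(Q)$, and $\|Q-J/n\|\le3\delta$. The upper bound follows from Theorem \ref{thm:part}(i).

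For the lower bound, fix a large $D$ and let $\delta$ be much smaller than $D^{-200}$. Keeping each edge with probability $1/2$ multiplies the expected number of embeddings by $2^{-e(H)}$. By Lemma \ref{lem:sample}, the result is $(d/2,\delta+(d/2)^{-0.45})$-pseudorandom with probability at least $e^{-n/d}$.

Iterating, and losing a factor of at most $e^{-n/D}$ in total, we may assume that $D^{200}\le d\le2D^{200}$ and $\delta\le D^{-85}$. Lemma \ref{lem:bal} now gives a doubly stochastic matrix $P\le(1+C\delta)Q$ with $\|P-J/n\|\le C\delta$. By Theorem \ref{thm:part}(ii),
\[
N(Q)\ge(1+C\delta)^{-n}\exp(-D^{-1/3}n),
\]
as required.
\end{proof}

\end{document}
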